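\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bq}{\mathbf q}

\title{Central configurations of $n$ equal masses in dimension $n-2$, for every $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge4$ we list all Newtonian central configurations of $n$ equal masses which span a space of dimension $n-2$. There are exactly $\lfloor (n-2)^2/4\rfloor+2$ of them. We determine their symmetry groups, and each contains a reflection. No computer is used. The case $n=5$ is the spatial five-body theorem of Moczurad and Zgliczy\'nski. We also give the exact count for nearly equal masses. In dimension $n-3$, reflection symmetry fails for every $n\ge7$.
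\end{abstract}

\tableofcontents

\section{Introduction}

Positions $\bq_1,\dots,\bq_n$ of $n$ point masses form a \emph{central configuration} (CC) if the gravitational acceleration of each body is a common multiple of its position relative to the center of mass. The \emph{dimension} of a CC is that of its affine span, and a \emph{reflection} always means a reflection in a hyperplane of that span. The only CC of dimension $n-1$ is the regular simplex. Those of dimension $n-2$ are called \emph{Dziobek configurations}. They include the non-collinear planar CCs of four bodies and the non-planar spatial CCs of five bodies.

\subsection{State of the art}

Albouy \cite{A95,A96} proved that the Dziobek configurations of four equal masses are symmetric and, using computer algebra, that there are three of them. Huangfu and Shen \cite{HS} recently treated other homogeneous potentials. For five equal masses, the symmetric spatial CCs were studied by Kotsireas and Lazard \cite{KL}, and the isolated ones by Lee and Santoprete \cite{LS}. Moczurad and Zgliczy\'nski \cite{MZ20} proved by interval arithmetic that there are exactly four non-planar spatial CCs of five equal masses and nine of six, and that each has a reflection symmetry.

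Less is known for general $n$. Moeckel \cite{M} proved that Dziobek configurations are finite in number for generic masses. This does not cover any prescribed masses. Finiteness for all masses was obtained for $n=5$ by Liu and Liu \cite{LL}. Configurations made of a regular simplex and two bodies on its axis were studied by Leandro \cite{L}, who proved finiteness in every dimension and counted them in dimensions two and three, and by Dias and Tsai \cite{DT} for the logarithmic potential. Albouy, Fu and Sun \cite{AFS} proved a symmetry theorem for convex configurations formed by two simplices with a common facet. They note that for $n\ge6$ other convex configurations occur, to which their argument does not apply. We know of no earlier proof of symmetry, or even of finiteness, for the Dziobek configurations of $n\ge6$ equal masses.

\subsection{Main result}

A Dziobek configuration satisfies a relation $\sum x_i\bq_i=0$ with $\sum x_i=0$, unique up to a factor. Its \emph{type} is the list of multiplicities of the distinct values of the $x_i$, in decreasing order of the values. A list is identified with its reverse.

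\begin{theorem}\label{main}
Let $n\ge4$. Up to similarity and permutation of bodies, there are exactly
\[
\left\lfloor \frac{(n-2)^2}{4}\right\rfloor+2
\]
CCs of $n$ equal masses of dimension $n-2$. There is one of each of the following types:
\begin{enumerate}
\item $(p,r)$, with $p\ge r\ge1$ and $p+r=n$;
\item $(p,q,r)$, with $p\ge r\ge2$, $q\ge1$ and $p+q+r=n$;
\item $(1,n-2,1)$.
\end{enumerate}
The symmetry group is $S_p\times S_r$, $S_p\times S_q\times S_r$ and $S_{n-2}$, respectively, extended by an element of order two when $p=r$ in the first two cases. Each of these CCs has a reflection symmetry.
\end{theorem}

The six-body theorem of \cite{MZ20} concerns dimension $n-3$. Its symmetry assertion does not extend to any larger $n$.

\begin{theorem}\label{sharp}
For every $n\ge7$ there is a CC of $n$ equal masses of dimension $n-3$ with no reflection symmetry.
\end{theorem}

In dimension $n-3$ a reflection always exists for $n=4$ (by Moulton's uniqueness theorem for collinear CCs), $n=5$ \cite{MZ19} and $n=6$ \cite{MZ20}. So the question of reflection symmetry is now settled for all $n$ in both dimensions $n-2$ and $n-3$. We do not reprove the count of nine for $n=6$, and we do not list the CCs in $\mathbb R^3$ for $n\ge7$.

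Our equations are those of Dziobek, in the form used in \cite{A95,AFS}. The idea of obtaining symmetry by comparing them for different bodies is Albouy's. We combine it with an integral representation which expresses the Newtonian equations as an average of rational ones.

\subsection{Structure of the paper}

Section~\ref{s:eq} recalls the equations, and Section~\ref{s:red} rewrites them with divided differences. Section~\ref{s:sym} shows that only the listed types occur. Section~\ref{s:uniq} shows that each occurs once. Section~\ref{s:list} completes the proof of Theorem~\ref{main}. Section~\ref{s:near} treats nearly equal masses, and Section~\ref{s:sharp} proves Theorem~\ref{sharp}.

\section{Equations for central configurations}\label{s:eq}

Let the masses $m_i>0$ have sum $1$. After scaling, a CC is a solution of
\begin{equation}\label{cc}
\sum_{j\ne i}m_j\bigl(|\bq_i-\bq_j|^{-3}-1\bigr)(\bq_i-\bq_j)=0,\qquad i=1,\dots,n.
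\end{equation}
Put $\varphi(\xi)=(1-\xi)^{-2/3}$ for $\xi<1$. We use Dziobek's equations in the following form \cite[Sections 2 and 4]{AFS}. If a solution of \eqref{cc} has dimension $n-2$, then there is $x\in\mathbb R^n\setminus\{0\}$ with
\begin{equation}\label{dz}
\sum m_ix_i=0,\qquad \sum m_ix_i\bq_i=0,\qquad |\bq_i-\bq_j|^2=\varphi(x_ix_j)\quad(i\ne j).
\end{equation}
Conversely, \eqref{dz} implies \eqref{cc}. The first two relations imply that $\sum_j m_jx_j|\bq_i-\bq_j|^2$ does not depend on $i$.

Except in Section~\ref{s:near}, the masses are equal. A \emph{solution} will mean a vector $x\neq0$ such that
\begin{equation}\label{sys}
\sum x_i=0,\qquad x_ix_j<1\ \ (i\ne j),\qquad h_1=\dots=h_n,\quad\text{where }h_i=\sum_{j\ne i}x_j\varphi(x_ix_j).
\end{equation}
The common value of the $h_i$ is denoted by $c$. If $x$ is a solution, so is $-x$. We classify all solutions, and show in Section~\ref{s:list} that each comes from a CC. Bodies with the same value of $x_i$ form a \emph{group}.

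Solutions are the non-zero critical points, on the hyperplane $\sum x_i=0$, of
\[
E(x)=\sum_{i<j}\int_0^{x_ix_j}\varphi(\xi)\,d\xi .
\]
Let $H$ be the Hessian of $E$, and put
\[
g(\xi)=(\xi\varphi(\xi))',\qquad F(y)=\sum_{j=1}^n x_j\varphi(yx_j)-y\varphi(y^2).
\]
If $|x_i|<1$, which holds whenever $x_i$ is a repeated value, then
\begin{equation}\label{hess}
h_i=F(x_i),\qquad H_{ij}=g(x_ix_j)+\delta_{ij}F'(x_i).
\end{equation}
Thus $H$ acts as the scalar $F'(w)$ on zero-sum vectors supported in the group with value $w$.

For $x\ne0$ in the hyperplane, $E(\sqrt\lambda\,x)$ has positive second derivative in $\lambda$. Its first derivative is $-|x|^2/2$ at $\lambda=0$ and tends to $+\infty$ at the end of its domain. Hence \emph{on each open ray $E$ has exactly one critical point, and it is a non-degenerate minimum}.

\section{The reduced system of equations}\label{s:red}

Square brackets denote divided differences. Euler's integral gives
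\[
\varphi(\xi)=\int_0^1\frac{d\mu(U)}{1-U\xi},\qquad d\mu=\frac{\sqrt3}{2\pi}\,U^{-1/3}(1-U)^{-2/3}\,dU.
\]
Therefore
\[
\varphi[\xi_0,\dots,\xi_j]=\int\frac{U^j\,d\mu}{\prod_i(1-U\xi_i)},\qquad g(\xi)=\int\frac{d\mu}{(1-U\xi)^2}.
\]
We often use Chebyshev's inequality in this form: multiplying a positive measure by a positive increasing function does not lower the mean of an increasing function. We also need that
\begin{equation}\label{mono}
\varphi[\xi,\eta]/\varphi(\xi)\ \text{ is strictly increasing in }\xi,\qquad (1-\xi)\varphi[\xi,\eta]\ \text{ is decreasing in }\xi .
\end{equation}
The first quantity equals $(1-\eta)^{-1}(\chi^{2/3}-1)/(\chi-1)$ with $\chi=(1-\xi)/(1-\eta)$, so the first claim follows by concavity. The second follows from the integral.

Regard $h_i$ as a function of the node $x_i$. For two bodies with values $y\ne d$,
\begin{equation}\label{pair}
h[y,d]=\sum_w w^2\varphi[yw,dw]-\varphi(yd),
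\end{equation}
where $w$ runs over the values of the other $n-2$ bodies. For three bodies with values $a,b,d$, put
\[
\Pi=(1-Uab)(1-Uad)(1-Ubd),\qquad \pi_w=\frac{\Pi}{(1-Uaw)(1-Ubw)(1-Udw)},
\]
\[
T=\int\frac{U\,d\mu}{\Pi},\qquad \av f=\frac1T\int f\,\frac{U\,d\mu}{\Pi}.
\]
Let $w$ run over the values of the other $n-3$ bodies, and let $xh$ denote the vector $(x_ih_i)$. Then
\begin{align}
\Theta:=h[a,b,d]&=T\Bigl\langle \sum_w Uw^3\pi_w-(a+b+d)+2Uabd\Bigr\rangle,\label{tripleB}\\
(xh)[a,b,d]&=T\Bigl\langle \sum_w w^2\pi_w-U^{-1}\Bigr\rangle.\label{tripleA}
\end{align}
Indeed, for the kernel $1/(1-U\xi)$ in place of $\varphi$ these are elementary identities of rational functions, and we integrate them in $U$. At a solution, \eqref{pair}--\eqref{tripleA} vanish whenever the nodes are distinct.

\section{Symmetries}\label{s:sym}

\subsection{Concave configurations}

\begin{lemma}\label{concave}
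Let $x_1>0>x_2\ge\dots\ge x_n$ satisfy the first two conditions in \eqref{sys}. Then the right-hand side of \eqref{tripleB}, formed with the bodies $1,2,n-1$, is negative.
\end{lemma}

\begin{proof}
Fix $U>0$ and multiply all entries by $\sqrt U$. Call the resulting values $a,-B,-C,-D$ for the bodies $1,2,n-1,n$, and $-W$ for any other body. Then $B\le W\le C\le D$, $C<1$ and $a=B+C+D+\sum W$. It suffices to show, for all but one $U$, that
\begin{equation}\label{conc}
D(1+D^2\pi_{-D})+\sum W(1+W^2\pi_{-W})>2aBC .
\end{equation}
The function $W\mapsto W^2\pi_{-W}$ is increasing. Hence
\[
1+W^2\pi_{-W}\ge 1+\frac{B^2(1+aC)}{1-B^2}\ge1+2B^2C^2>2BC.
\]
Put $y=B(B+2C)$, so that $y\le aB$ and $y\le3C^2$. Then
\[
1+D^2\pi_{-D}-2y\ge 1+\frac{C^2(1+y)}{1-C^2}-2y=\frac{1-y(2-3C^2)}{1-C^2}.
\]
The last numerator is at least $\min\{1,(1-3C^2)^2\}$. Since $2Dy\ge2BC(B+C+D)$, adding these estimates gives \eqref{conc} unless $3C^2=1$.
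\end{proof}

Suppose a solution has exactly one positive entry $x_1=a$. Then $c=h_1<0$. So no entry is zero, because $x_i=0$ gives $h_i=0$. By Lemma~\ref{concave}, $x_2=\dots=x_{n-1}=:b$. The type is therefore $(1,n-1)$ or $(1,n-2,1)$. For two coinciding nodes, $\Theta=(h[a,b]-F'(b))/(a-b)$, so the lemma also gives
\begin{equation}\label{concF}
F'(b)>0 .
\end{equation}
The case of exactly one negative entry is obtained by changing sign.

\subsection{Convex configurations}

We call a solution \emph{convex} if it has at least two positive and at least two negative entries. When there are exactly two positive entries, their equality is proved in \cite{AFS}.

\begin{lemma}\label{double}
In a convex solution the largest and the smallest values are both repeated, and $F'<0$ at both.
\end{lemma}

\begin{proof}
Let $a\ge b>0$ be the two largest entries, and let $d=-D$ be the negative entry closest to zero. Then $b<1$ and $D<1$. Let $w$ run over the other $n-3$ entries, and put
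\[
f_y(w)=\frac{w^2\varphi[yw,dw]}{\varphi(yd)},\qquad L_a=f_a(b)+\sum_w f_a(w),\qquad L_b=f_b(a)+\sum_w f_b(w).
\]
By \eqref{pair}, $L_a=L_b=1$. Define $\kappa_+=f_a(b)/b$ and $\kappa_-=f_a(d)/D$, and define $P$ by $\kappa_+P=\sum_{w>0}f_a(w)$.

We first estimate $L_a-L_b$ without using the equations. For $w\le d$, both $\varphi[yw,dw]/\varphi(yw)$ and $\varphi(yw)/\varphi(yd)$ are non-increasing in $y>0$. So $f_a(w)\le f_b(w)$. For $0<w\le b$, \eqref{mono} gives
\[
\frac{f_b(w)}{f_a(w)}\ge\frac{(1-ab)(1+bD)}{(1-b^2)(1+aD)}=1-\frac{(a-b)(b+D)}{(1-b^2)(1+aD)} .
\]
In the same way,
\[
\frac{f_b(a)}{f_a(b)}\ge\Bigl(\frac{a(1+bD)}{b(1+aD)}\Bigr)^2\ge1+\frac{2(a-b)}{b(1+aD)} .
\]
Consequently
\begin{equation}\label{LL}
L_a-L_b\le\frac{(a-b)\kappa_+}{1+aD}\Bigl(\frac{(b+D)P}{1-b^2}-2\Bigr).
\end{equation}

We claim that the last factor is negative. On each side of zero, $f_a(w)/|w|$ increases with $|w|$. Thus the positive $w$ have sum at least $P$, and the negative $w$ have sum at most $-(P+a+b-D)$. It follows that
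\[
1=L_a\ge\kappa_+(P+b)+\kappa_-(P+a+b-D).
\]
If the claim fails, then $P+b\ge Q:=(2+bD-b^2)/(b+D)$, and so
\begin{equation}\label{Qineq}
1\ge\kappa_+Q+\kappa_-(Q+a-D).
\end{equation}
Regard the right-hand side as a function of $a\ge b$. The factor $\kappa_+$ increases. By \eqref{mono}, $\partial_a\log\kappa_-\ge-D/(3(1+aD))$. Also $0<D(Q+a-D)\le2+aD$. Hence the second term increases too, and \eqref{Qineq} holds with $a=b$. For $a=b$,
\[
(b+D)\kappa_+=\varphi\Bigl(\frac{b(b+D)}{1+bD}\Bigr)-1,\qquad (b+D)\kappa_-=\varphi\Bigl(\frac{D(b+D)}{1+bD}\Bigr)-1 .
\]
For $0\le \xi<1$ we have $\varphi(\xi)-1\ge-\frac23\log(1-\xi)\ge\frac43\,\xi/(2-\xi)$. So the two terms in \eqref{Qineq} are at least $\frac43\,b/(b+D)$ and $\frac43\,D/(b+D)$. Their sum exceeds $1$, which proves the claim.

Now \eqref{LL} forces $a=b$. Since \eqref{LL} remains valid when the entry $a$ alone is increased, we may differentiate it at $a=b$. By \eqref{hess} and \eqref{pair}, the derivative of its left-hand side is $F'(a)/((a+D)\varphi(ad))$. Thus $F'(a)<0$. Apply the same argument to $-x$.
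\end{proof}

\begin{lemma}\label{three}
In a convex solution, $x_i^2<2/3$ for all $i$, and there are at most three distinct values. If there are three, $a>b>d$, then $F'(b)>0$. If moreover $b\ge0$, then $|d|\le a$.
\end{lemma}

\begin{proof}
Let $a$ and $d=-D$ be the extreme values. For the first assertion assume $t=D/a\le1$, and put $z=a^2$. In $h[a,d]=0$ keep only one term with $w=a$ and one with $w=d$, which exist by Lemma~\ref{double}. This gives
\[
\varphi(z)+t\le\varphi(z)+t\varphi(zt^2)\le2(1+t)(1+zt)^{-2/3}.
\]
If $z\ge2/3$, then $\varphi(z)\ge3^{2/3}>2.08$, and
\[
(\varphi(z)+t)(1+zt)^{2/3}\ge(2.08+t)\Bigl(1+\frac{4t}9-\frac{4t^2}{81}\Bigr)\ge2.08+1.92\,t>2(1+t).
\]
Hence $z<2/3$.

On $(-1,1)$ write $F=F_1-F_2$ with $F_2(y)=y\varphi(y^2)$. Let
\[
\mathcal Lf=\bigl(1-\tfrac23y^2\bigr)f''-\tfrac{32}9\,yf'-\tfrac{80}{27}f .
\]
Since $\mathcal L(1-yw)^{-5/3}=\frac{40}9(w^2-\frac23)(1-yw)^{-11/3}$, we have $\mathcal LF_1'<0$. Next, $F_2'=\sum_j b_jy^{2j}$, where $b_0=1$ and $b_{j+1}/b_j=(2j+3)(j+\frac23)/((2j+1)(j+1))$. Therefore
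\[
\mathcal LF_2'=\sum_j b_j\bigl(\tfrac43j^2+\tfrac{26}9j+\tfrac{28}{27}\bigr)y^{2j}>0 .
\]
So the positive function $F_1'/F_2'$ has negative second derivative at each of its critical points. Hence $F'$ has at most two zeros, and $F-c$ has at most three. If $F-c$ has three zeros, then $F'$ has the sign pattern $-,+,-$. In particular $F'(b)>0$, and $F<c$ on $(d,b)$.

Let $b\ge0$, and let $p,q,r$ be the multiplicities of $a,b,d$. Since $F(0)=0$, we get $c\ge0$. Using $pa+qb=rD$, we have
\[
F(y)/y=pa(a+D)\varphi[ay,dy]+qb(b+D)\varphi[by,dy]-\varphi(y^2).
\]
This is $\ge0$ at $y=a$ and $\le0$ at $y=d$. As $\varphi[ab,ad]\le\varphi[a^2,ad]$ and $\varphi[bd,d^2]\ge\varphi[ad,d^2]$, we obtain
\[
\frac{\varphi(a^2)}{\varphi[a^2,ad]}\le pa(a+D)+qb(b+D)\le\frac{\varphi(d^2)}{\varphi[d^2,ad]} .
\]
By \eqref{mono}, $d^2\le a^2$.
\end{proof}

Thus every solution has one of the types in Theorem~\ref{main}.

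\section{Existence and uniqueness for each type}\label{s:uniq}

The vectors of a type $(p,r)$ form, up to sign and permutation, a single ray. On it $h$ is constant on each group, so the unique critical point of $E$ on the ray is a solution. This settles the types $(p,r)$.

For a three-valued type, let $V$ be the plane of zero-sum vectors which are constant on each group. As before, non-zero critical points of $E|_V$ are solutions.

\subsection{The types $(p,q,r)$ with $p,r\ge2$}

\begin{proposition}\label{pos}
At every solution of type $(p,q,r)$ with $p,r\ge2$, the form $H$ is positive definite on $V$.
\end{proposition}

\begin{proof}
Change sign if necessary, so that the values are $a>b\ge0>d=-D$. Let $p,q,r$ be their respective multiplicities. Put
\[
z=a^2,\qquad s=b/a,\qquad t=D/a,\qquad A=Uz .
\]
By Lemma~\ref{three}, $z<2/3$, $0\le s<1$ and $0<t\le1$. In the notation of Section~\ref{s:red}, $\Pi=(1-As)(1+At)(1+Ast)$ and
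\[
\pi_a=\frac{1+Ast}{1-A},\qquad\pi_b=\frac{1+At}{1-As^2},\qquad\pi_d=\frac{1-As}{1-At^2}.
\]

\emph{Step 1: bounds for means.} Let $k=\av U$, $N=\av{1/U}$ and $k_w=\av{U\pi_w}/\av{\pi_w}$ for $w=a,b,d$. We claim that
\begin{equation}\label{means}
kN\ge1,\qquad k\ge\tfrac45,\qquad N\le\tfrac32+\tfrac t6,\qquad k_w\le\tfrac{11}{12},\qquad k\le k_a,\qquad k_b\le k_a .
\end{equation}
The first bound is the Cauchy--Schwarz inequality. The others follow from Chebyshev's inequality. Since $(1+At)/\Pi$ increases with $U$,
\[
k\ge\frac{\varphi[0,0,-\frac23]}{\varphi[0,-\frac23]}=\frac{2}{3(1-(3/5)^{2/3})}-\frac32=0.809\ldots,\qquad
N\le\frac{zt}{(1+zt)^{2/3}-1}\le\frac32+\frac{zt}4 .
\]
Since $(1-\frac23U)^2\pi_w/\Pi$ decreases,
\[
k_w\le\frac{\varphi[0,\frac23,\frac23]}{\varphi'(\frac23)}=\frac38+\frac{9}{8\cdot3^{2/3}}=0.9158\ldots<\frac{11}{12}.
\]
Finally, $\pi_a$ and $\pi_a/\pi_b$ are increasing.

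\emph{Step 2: bounds for the solution.} Put $\psi_w=Uw^2\pi_w$, $e=1+s-t+2Ast$ and
\[
X_a=(p-1)\av{\psi_a},\qquad X_b=(q-1)\av{\psi_b},\qquad X_d=(r-1)\av{\psi_d}.
\]
Equations \eqref{tripleB} and \eqref{tripleA} give
\begin{equation}\label{XX}
X_a+sX_b-tX_d=\av e,\qquad X_a+X_b+X_d\le\tfrac{11}{12}N .
\end{equation}
In the equation $h[b,d]=0$ use $b\varphi[b^2,bd]\le a\varphi[ab,ad]$. This gives
\[
\varphi(bd)\le\bigl((r-1)D+D-b\bigr)a\,\varphi[ab,ad]+(r-1)D^2\varphi[bd,d^2].
\]
Put $Z=(r-1)tz$ and $\omega=kz^2st$, and divide by $T$. The left-hand side becomes $N+(t-s)z-\omega$. The two terms on the right become
\[
(Z+(t-s)z)(1+kzst)\qquad\text{and}\qquad Zt(1-kzs)+(1+t)tzX_d .
\]
Hence $(1+t)(Z+tzX_d)\ge N-\omega(1+t-s)$. Since $N\ge1$ and $s\ge\omega t$, the right-hand side is at least $(N-\omega)(1-\omega t)$.

By Jensen's inequality, $X_d=Zt\av{U\pi_d}\ge Zt(1-zs)k/(1-kzt^2)$. Thus
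\[
t(Z+tzX_d)\le \frac{(1-\omega t)X_d}{k(1-zs)}.
\]
Combining the two estimates, we get
\begin{equation}\label{Xd}
(1+t)X_d\ge tk(1-zs)(N-\omega)\ge tkN-kzst\,(N+kzt).
\end{equation}
Insert this in the first relation of \eqref{XX}, where $\av e=1+s-t+2kzst$. By \eqref{means}, $N+kzt\le2+t/3$. We obtain
\[
X_a+sX_b\ge s+\frac1{1+t},\qquad X_a+sX_b+X_d\ge1+s-t+tkN-\tfrac29st^2 .
\]
Subtracting the last inequality from the second relation of \eqref{XX} gives
\[
0\le(1-s)X_b\le\bigl(\tfrac32+\tfrac t6\bigr)\bigl(\tfrac{11}{12}-\tfrac45t\bigr)-1-s+t+\tfrac29st^2\le\tfrac38-s+\tfrac29t^2\bigl(s-\tfrac35\bigr).
\]
This is impossible for $s>3/5$. Hence $0\le(1-s)X_b\le\frac38-s$, and therefore
\begin{equation}\label{Xa}
s\le\frac38,\qquad As\le zs\le\frac14,\qquad X_a\ge\frac1{1+t}+\frac{5s}{8(1-s)} .
\end{equation}
Now $(1-U/4)/\Pi$ is decreasing, so $N\ge1/\bigl(4(1-(3/4)^{2/3})\bigr)>1.43$. Also $\omega\le1/6$. Thus $k(N-\omega)>1$, and \eqref{Xd} gives
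\begin{equation}\label{Xd2}
X_d\ge\frac{3t}{4(1+t)} .
\end{equation}

\emph{Step 3: a criterion for positivity.} Describe $u\in V$ by the sums $u_a,u_b,u_d$ of its coordinates over the groups. By \eqref{hess},
\[
H(u,u)=\sum_{y,w\in\{a,b,d\}}g(yw)u_yu_w+\frac{F'(a)}pu_a^2+\frac{F'(b)}qu_b^2+\frac{F'(d)}ru_d^2 .
\]
Since $F'(b)>0$, it suffices to treat the form $H_0$ obtained by omitting the term with $F'(b)$.

The coefficient vectors of the divided differences $[b,d]$ and $[a,b,d]$ form a basis of $V$. Pairing them with $u$ in $H_0/T$ gives linear forms $\sum\Xi_wu_w$ and $\sum\Lambda_wu_w$. To write them down, put
\[
\sigma_w=\sum_{y\in\{a,b,d\}}\frac1{1-Uyw},\qquad \sigma'=\sigma_b-\frac1{1-As},\qquad \Psi_w=\frac{w^2g[aw,bw,dw]}T=\av{\psi_w\sigma_w}.
\]
Then
\begin{gather*}
\Lambda_a=\Psi_a+\frac{F'(a)}{Tp(a-b)(a+D)},\qquad\Lambda_b=\Psi_b,\qquad\Lambda_d=\Psi_d+\frac{F'(d)}{Tr(a+D)(b+D)},\\
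\Xi_a=a\Bigl\langle\frac{1+Ast}{1-As}+\frac{1+Ast}{1+At}\Bigr\rangle,\qquad \Xi_b=b\av{\pi_b(1-As)\sigma'},\qquad \Xi_d=-DM-(a+D)\Lambda_d,
\end{gather*}
where
\[
M=\frac{g[ad,bd]}T=\Bigl\langle\frac{1-As}{1+At}+\frac{1-As}{1+Ast}\Bigr\rangle .
\]
The form $H_0$ is positive definite if $\Xi_b>\Xi_d$ and
\[
(\Xi_b-\Xi_d)(\Lambda_a-\Lambda_b)+(\Xi_a-\Xi_b)(\Lambda_d-\Lambda_b)>0 .
\]
The last expression does not change when a multiple of $\Xi$ is subtracted from $\Lambda$. By \eqref{Xa}, $\Xi_a\ge1.6\,a>\Xi_b\ge0$. Subtracting $(\Lambda_a/\Xi_a)\Xi$, we see that it suffices to prove that $\Lambda_a>0$ and
\begin{align}
&\Lambda_b\,\Xi_a\le\Lambda_a\,\Xi_b,\tag{I}\\
&DM>|\Lambda_d|\,(\Xi_a/\Lambda_a+a+D)\qquad\text{if }\Lambda_d<0 .\tag{II}
\end{align}
Indeed, for either sign of $\Lambda_d$ we then have $\Xi_d<0$ and $\Lambda_d-(\Lambda_a/\Xi_a)\Xi_d>0$.

\emph{Step 4: lower bounds for $\Lambda_a$ and $\Lambda_d$.} Let $\partial_a\Theta$ and $\partial_d\Theta$ be the derivatives of \eqref{tripleB} with respect to the nodes, with the other $n-3$ entries fixed. As $h$ is constant at a solution, \eqref{hess} gives
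\[
p\Lambda_a=(p-1)\Psi_a+\partial_a\Theta/T,\qquad r\Lambda_d=(r-1)\Psi_d+\partial_d\Theta/T .
\]
In these derivatives each of the other $n-3$ bodies contributes a non-negative term. Keeping only those with value $a$, we get
\begin{align*}
\partial_a\Theta/T&\ge(p-1)\Bigl\langle\frac{A\psi_a}{1-A}\Bigr\rangle-\av{J_a},& J_a&=1+2Ast+eA\Bigl(\frac s{1-As}-\frac t{1+At}\Bigr),\\
\partial_d\Theta/T&\ge(p-1)\Bigl\langle\frac{A\psi_a}{1+At}\Bigr\rangle-\av{J_d},& J_d&=1-2As+eA\Bigl(\frac1{1+At}+\frac s{1+Ast}\Bigr).
\end{align*}
By \eqref{Xa}, $0\le e\le1+s-t/2\le11/8$. Put $\zeta=k_az$. By \eqref{means}, $\av A\le\zeta\le2/3$ and $z\le5\zeta/4$.

The bracket in $J_a$ is at most $4s/3-3t/5$, and $\frac{11}8(4s/3-3t/5)\le2s(1-t)$. Hence $J_a\le1+2As$. Also $\sigma_a+A/(1-A)\ge3+(1+s)A+2A^2$, and the mean of $A$ with the weight $\psi_a$ is at least $\zeta$. Therefore
\begin{equation}\label{La}
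p\Lambda_a\ge X_a\bigl(3+(1+s)\zeta+2\zeta^2\bigr)-1-2s\zeta .
\end{equation}
With \eqref{Xa} this gives
\begin{equation}\label{La2}
p\Lambda_a\ge\frac{3+\zeta}{1+t}-1\ge\frac{2-t}{1+t}\Bigl(1+\frac\zeta3\Bigr)>0 .
\end{equation}

By Chebyshev's inequality, $(p-1)\av{A\psi_a/(1+At)}\ge X_a\av{A/(1+At)}$. By \eqref{Xa},
\[
e-X_a\le\tfrac38s+\tfrac43st-\tfrac12t^2\le s\bigl(\tfrac38+\tfrac43t(1-t)\bigr).
\]
It follows that
\[
J_d-\frac{X_aA}{1+At}\le1+As\bigl(e-2+\tfrac38+\tfrac43t(1-t)\bigr)\le1+As\bigl(-\tfrac14+\tfrac56t-\tfrac43t^2\bigr)\le1 .
\]
Moreover $\sigma_d\ge3-At(1+s-t)>8/3$. So \eqref{Xd2} gives $r\Lambda_d\ge2t/(1+t)-1$. Since $rt\ge p$,
\begin{equation}\label{Ld}
p\Lambda_d\ge-\frac{t(1-t)}{1+t}.
\end{equation}

\emph{Step 5: proof of (I) and (II).} By \eqref{Xa}, the integrand in $\Xi_a/a$ is at most $2+A(1+t)/2-3At/8$. Hence
\[
\Xi_a/a\le2+\tfrac58\zeta\le2(1+\zeta/3).
\]
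Divide (II) by $D$. By \eqref{La2}, \eqref{Ld} and $p\ge2$, its right-hand side is then at most
\[
(1-t)\Bigl(\frac2{2-t}+\frac12\Bigr)\le\frac32-t .
\]
On the other hand, $M\ge\frac34\bigl(2-zt(1+s)\bigr)\ge\frac32-\frac{11}{16}t$. This proves (II).

Inequality (I) is trivial for $b=0$, so let $b>0$. Put $v=zs\le\frac14$. Since $\sigma'\ge2-v$,
\[
\frac{\sigma_b}{(1-As)\sigma'}\le\frac1{1-v}\Bigl(1+\frac1{(1-v)(2-v)}\Bigr)\le\frac32+3.4\,v\le\frac32+1.6\,\zeta .
\]
The middle inequality holds by convexity, the value at $v=\frac14$ being $148/63$. The function $(1-As)\sigma'$ decreases, so the mean of $A$ with the weight $\pi_b(1-As)\sigma'$ is at most $k_bz\le\zeta$. Hence $\Lambda_b\le s\zeta(\frac32+1.6\,\zeta)\,\Xi_b/a$, and
\[
\Lambda_b\,\Xi_a/\Xi_b\le s\zeta\bigl(\tfrac32+1.6\,\zeta\bigr)\bigl(2+\tfrac58\zeta\bigr)\le s\zeta(3+5\zeta).
\]
Averaging $1/\pi_a\le1-A$ with the weight $\pi_a$ gives $1/\av{\pi_a}\le1-\zeta$. Thus
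\[
p\zeta=X_a/\av{\pi_a}+\zeta\le X_a(1-\zeta)+\zeta .
\]
By \eqref{La} and \eqref{Xa},
\begin{align*}
p\Lambda_a-ps\zeta(3+5\zeta)&\ge X_a\bigl((1-s)(3+\zeta)+(2+5s)\zeta^2\bigr)-1-5s\zeta-5s\zeta^2\\
&\ge\tfrac12+\tfrac38s+\bigl(\tfrac12-5s\bigr)\zeta+\tfrac78\zeta^2 .
\end{align*}
Here we used $(1-s)X_a\ge(4+s)/8$ and $(2+5s)(\frac12+\frac58s)-5s\ge\frac78$. The last expression is affine in $s$ and positive for $s=0$. For $s=3/8$ it equals $(41-88\zeta+56\zeta^2)/64$, which has negative discriminant. This proves (I).
\end{proof}

\begin{proposition}\label{exist}
For $p,r\ge2$ and $q\ge1$ there is exactly one solution with values $a>b>d$ of multiplicities $p,q,r$, up to permutation.
\end{proposition}

\begin{proof}
Parametrize the rays of $V$ on which $a\ge b\ge d$ by $\theta=(b-d)/(a-d)\in[0,1]$. Let $\mathcal E(\theta)$ be the minimum of $E$ on the ray. By Section~\ref{s:eq}, $\mathcal E$ is smooth and its critical points correspond to solutions. At such a point, $\mathcal E''$ has the sign of $\det H|_V$.

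The endpoints are the convex solutions of types $(p,q+r)$ and $(p+q,r)$. At each of them, the vector of $V$ which splits the merged group is a negative direction of $H$, by Lemma~\ref{double}. So both endpoints are strict local maxima, and $\mathcal E$ has an interior minimum. By Proposition~\ref{pos}, every interior critical point is a strict local minimum. Hence there is only one.
\end{proof}

\subsection{The type $(1,n-2,1)$}

\begin{proposition}\label{kite}
Up to sign and permutation there is exactly one solution of type $(1,n-2,1)$. At it, $H|_V$ is non-degenerate.
\end{proposition}

\begin{proof}
By Section~\ref{s:sym} we may take the values to be $a$, $b=-B$ and $d=-D$, with $0<B<D$. Put $q=n-2$ and $\rho=B/D$. We also allow $\rho=1$. Put
\[
\ell=q\rho,\qquad v=aD,\qquad y=aB=\rho v,\qquad\tau=BD=\frac{\rho v}{1+\ell},
\]
so that $B^2=\rho\tau$ and $\Pi=(1+Uy)(1+Uv)(1-U\tau)$. The equation $h[a,d]=0$ reads
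\begin{equation}\label{curve}
qB^2\varphi[-y,\tau]=\varphi(-v),\qquad\text{that is,}\qquad \ell\bigl(\varphi(\tau)-\varphi(-y)\bigr)=(2+\ell)\varphi(-v).
\end{equation}
In the second form, the left-hand side increases in $v$ from $0$ to $\infty$ and the right-hand side decreases. So \eqref{curve} defines a smooth function $v(\rho)$ on $(0,1]$, and $v\to\infty$ as $\rho\to0$. By \eqref{tripleB}, with $S=\int U^2d\mu/\Pi$,
\[
\Theta=BvS\bigl(2-(q-1)(G_1+G_2)\bigr),\qquad G_1=\frac T{vS},\qquad G_2=\frac{B^2\varphi[-y,\tau,B^2]}{vS}.
\]
By Lemma~\ref{concave}, $(q-1)(G_1+G_2)>2$ at $\rho=1$. As $\rho\to0$, both $G_1$ and $G_2$ tend to zero. Indeed, $B^2<\rho$, $y<1+q$, $G_2\le B^2(1+v)/(v(1-B^2))$ and, by Chebyshev's inequality, $S/T\ge2/(3(1+y))$. It remains to show that $G_1$ and $G_2$ have positive derivatives along the curve \eqref{curve}.

Let a dot denote $\rho\,d/d\rho$ along the curve, and write $\dot v=-\sigma v$ and $m=\ell/(1+\ell)$. The logarithmic derivatives of $y$, $\tau$ and $B^2$ are $c_1$, $-c_2$ and $c_3$, where
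\[
c_1=1-\sigma,\qquad c_2=\sigma+m-1,\qquad c_3=1-c_2 .
\]
Put $\hat v=v/(1+v)$ and
\[
f_1=\frac{Uy}{1+Uy},\qquad f_2=\frac{U\tau}{1-U\tau},\qquad f_3=\frac{Uv}{1+Uv},\qquad\lambda=c_1f_1+c_2f_2 .
\]
Let $M_0,M_1,M_2,M_3$ denote the means with respect to $d\mu$ multiplied, respectively, by
\[
\frac U{(1+Uy)(1-U\tau)},\qquad\frac U\Pi,\qquad\frac{U^2}\Pi,\qquad\frac{U^2}{(1+Uy)(1-U\tau)(1-UB^2)} .
\]
Differentiating the first form of \eqref{curve} gives
\begin{equation}\label{c3}
c_3=M_0\lambda+\tfrac23\sigma\hat v .
\end{equation}
Put $\varepsilon_i=M_0f_i$ and $\Delta=1-\varepsilon_1+\varepsilon_2+\frac23\hat v$. Since $\varepsilon_1\le\hat v<1$, solving \eqref{c3} yields
\[
\Delta c_2=1-m\varepsilon_1-\tfrac23(1-m)\hat v>0,\qquad\Delta c_3=\tfrac23(2-m)\hat v-(1-m)\varepsilon_1+\varepsilon_2>0 .
\]
In particular $0<\sigma<2$. The function $\lambda$ increases with $U$. This is clear if $c_1\ge0$, and otherwise $\partial_U\lambda\ge c_1y+c_2\tau=\ell\tau c_3>0$. Hence
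\[
\dot G_1/G_1=\sigma(1+M_1f_3-M_2f_3)+M_2\lambda-M_1\lambda>0 .
\]
Omitting positive terms and using \eqref{c3}, we also get
\[
\dot G_2/G_2\ge c_3+M_2\lambda-M_3\lambda\ge\tfrac23\sigma\hat v+M_0\lambda+M_2\lambda-\lambda(1).
\]
The mean of $U/(1-U\xi)$ with respect to $d\mu/(1-U\xi)$ is $\varphi'(\xi)/\varphi(\xi)=\frac23(1-\xi)^{-1}$. For $\xi=-y$ and for $\xi=\tau$, the weights of $M_0$ and $M_2$ are increasing multiples of $1/(1-U\xi)$. So for $i=1,2$ both $M_0f_i$ and $M_2f_i$ lie in $[\frac23f_i(1),f_i(1)]$, and
\[
0<M_0f_i+M_2f_i-f_i(1)\le f_i(1).
\]
Thus $\dot G_2>0$ if $c_1\ge0$. If $c_1<0$, then $f_1(1)\le\hat v$ gives $\dot G_2/G_2\ge\hat v(1-\sigma/3)>0$.

So $\Theta$ has exactly one zero on the curve, and this zero is simple and has $\rho<1$. The two equations meet transversally there, which means that $H|_V$ is non-degenerate.
\end{proof}

\section{The list of central configurations}\label{s:list}

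\begin{proof}[Proof of Theorem~\ref{main}]
We have found exactly one solution of each listed type, up to sign and permutation, and there are no others. To realize a solution $x$ as a configuration, consider
\[
K(u)=-\sum_{i\ne j}\varphi(x_ix_j)u_iu_j\qquad\text{on the hyperplane }\textstyle\sum u_i=0 .
\]
By \eqref{sys}, $x$ lies in the kernel of $K$. We show that $K$ is positive semidefinite of rank $n-2$.

On zero-sum vectors supported in a group with value $w$, we have $K(u)=\varphi(w^2)|u|^2$. These subspaces are $K$-orthogonal to one another and to the vectors constant on groups. This settles the case of two values.

In the case of three values, choose the sign of $x$ as in Section~\ref{s:uniq}. On $V$ we can write $K=K_au_a^2+K_bu_b^2+K_du_d^2$, where
\[
K_b=\varphi(b^2)/q+\varphi(ab)+\varphi(bd)-\varphi(b^2)-\varphi(ad).
\]
Here $K_b>0$. Indeed, if $b\ge0$ then $ab\ge b^2$ and $bd\ge ad$, while if $b<0$ then $bd\ge b^2$ and $ab\ge ad$. The kernel condition is $K_apa=K_bqb=K_drd$. If $b=0$, then $K=K_bu_b^2$. Otherwise the value of $K$ at $(1,0,-1)$ is $-K_b(qb)^2/(pa\cdot rd)>0$. In both cases $K|_V$ is positive semidefinite of rank one.

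By Schoenberg's criterion \cite{S}, the numbers $\varphi(x_ix_j)$ are the squared distances of a configuration of dimension $n-2$. Moreover $2|\sum x_i\bq_i|^2=K(x)=0$. So \eqref{dz} holds and the configuration is central.

The distances determine the products $x_ix_j$ for $i\neq j$, and hence also $x_i^2=-\sum_{j\ne i}x_ix_j$. So they determine $x$ up to sign. The symmetries are therefore the permutations which send $x$ to $\pm x$. The sign $-$ requires $p=r$ in a convex solution, and then it occurs by uniqueness. Exchanging two bodies of one group is the reflection in their bisecting hyperplane. Such a pair exists because there are at most three groups and $n\ge4$.

Finally, the number of pairs $p\ge r\ge2$ with $p+r\le n$ is $\lfloor(n-2)^2/4\rfloor$. The remaining types are $(n-1,1)$ and $(1,n-2,1)$.
\end{proof}

Each group forms a regular simplex. For $n=5$ the types correspond to the configurations of \cite{MZ20} as follows.
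\begin{center}
\begin{tabular}{c|l|c}
type & configuration & order of the symmetry group\\\hline
$(3,2)$ & triangular bipyramid & 12\\
$(2,1,2)$ & square pyramid & 8\\
$(4,1)$ & regular tetrahedron with its center & 24\\
$(1,3,1)$ & triangular pyramid with an inner body & 6
\end{tabular}
\end{center}
For $n=4,\dots,10$ the numbers of CCs are $3,4,6,8,11,14,18$.

\section{The number of CCs for nearly equal masses}\label{s:near}

\begin{theorem}
Let $n\ge4$. For all masses sufficiently close to equal, the number of labelled CCs of dimension $n-2$, up to similarity (reflections included), is
\[
\tfrac12\bigl(3^n-(n+2)2^n+3n^2+n+1\bigr).
\]
\end{theorem}

\begin{proof}
For equal masses, $H$ is non-degenerate on the hyperplane $\sum u_i=0$ at every solution. On zero-sum vectors supported in one group this follows from \eqref{concF} and Lemmas~\ref{double} and~\ref{three}. On vectors constant on groups it follows from Section~\ref{s:eq} and Propositions~\ref{pos} and~\ref{kite}.

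For general masses, the system is $\sum m_ix_i=0$ with $\sum_{j\ne i}m_jx_j\varphi(x_ix_j)$ independent of $i$. By the implicit function theorem each solution continues uniquely. The form $K$ keeps the kernel vector $(m_ix_i)$, so it stays positive semidefinite of rank $n-2$. Thus the continued solution gives a CC.

No other CCs appear, by compactness. No slab of width greater than $1$ can separate the bodies of a solution of \eqref{cc} into two non-empty sets: sum the equations, multiplied by $m_i$, over one set. So all distances are at most $n-1$. The identity $\sum_{i<j}m_im_j|\bq_i-\bq_j|^{-1}=\sum_{i<j}m_im_j|\bq_i-\bq_j|^2$ then bounds them from below. Hence $x$ stays in a compact subset of the domain $x_ix_j<1$. It also stays away from $0$, where the linearization of the system is injective. As the masses tend to equal ones, every limit point of $x$ is therefore a solution of \eqref{sys}.

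It remains to count labelled solutions up to sign. There are $2^{n-1}-1$ with two values and $n(n-1)$ of type $(1,n-2,1)$. The number of the others is half the number of ordered partitions into three non-empty blocks whose first and last blocks are not singletons, namely
\[
\tfrac12\bigl(3^n-3\cdot2^n+3-2n(2^{n-1}-2)+n(n-1)\bigr).
\]
Adding the three numbers gives the formula.
\end{proof}

For $n=4$ and $n=5$ the formula gives $19$ and $50$, in agreement with the tables in \cite[Section 7]{MZ20}. For $n=6$ it gives $166$.

\section{The question of symmetry in dimension $n-3$}\label{s:sharp}

Symmetric CCs can be produced by a general variational argument \cite{Mo}. Here we must control the dimension and exclude further symmetries, so we use an explicit construction.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $\theta_j=2\pi j/n$, and consider $\sum_{j=1}^{n-1}\cos\theta_j\,\varphi(\kappa\cos\theta_j)$. At $\kappa=0$ it equals $-1$. By Taylor's formula, $\xi\varphi(\xi)\ge\xi+\frac23\xi^2+\frac59\xi^3$. So at $\kappa=1$ the sum is at least
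\[
-1+\tfrac23\bigl(\tfrac n2-1\bigr)-\tfrac59=\tfrac19(3n-20)>0 .
\]
Choose $\kappa\in(0,1)$ at which the sum vanishes, and prescribe
\[
|\bq_i-\bq_j|^2=\varphi\bigl(\kappa\cos(\theta_i-\theta_j)\bigr),\qquad i\ne j .
\]
The corresponding form $K$ is circulant. On the Fourier mode $l\ne0$ its eigenvalue is $\varphi(\kappa)-\gamma_l$, where
\[
\gamma_l=\sum_{j=0}^{n-1}\varphi(\kappa\cos\theta_j)\cos l\theta_j .
\]
Our choice of $\kappa$ means that $\gamma_1=\varphi(\kappa)$. Each function $1/(1-U\kappa\cos\theta)$ is a multiple of a Poisson kernel. Its discrete Fourier coefficients are thus positive multiples of $\varrho^{\,l}+\varrho^{\,n-l}$ for some $\varrho\in(0,1)$. So $\gamma_l$ strictly decreases for $0\le l\le n/2$.

Hence $K$ is positive semidefinite, and its kernel is the plane $W$ of the modes $\pm1$. The distances are therefore realized in dimension $n-3$, with $\sum_j\cos(\theta_i-\theta_j)\bq_j=0$ for all $i$. Since $|\bq_i-\bq_j|^{-3}-1=-\kappa\cos(\theta_i-\theta_j)$, equation \eqref{cc} holds.

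The distances are strictly monotone in the cyclic distance of the indices. So the symmetry group is the dihedral group of order $2n$, and it acts on the span of the configuration as on $\{\sum u_i=0\}/W$. The $(-1)$-eigenspace of an involution has dimension equal to its number of transpositions minus the dimension of its $(-1)$-eigenspace in $W$. For a reflection of the $n$-gon this is at least $\lfloor(n-1)/2\rfloor-1$. For the half-turn, when $n$ is even, it is $n/2-2$. Both numbers are at least $2$ when $n\ge7$, so no symmetry is a reflection in a hyperplane.
\end{proof}

\end{document}
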